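\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb A}\newcommand{\BF}{\mathbb F}\newcommand{\BG}{\mathbb G}
\newcommand{\BM}{\mathbb M}\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CF}{\mathcal F}\newcommand{\CG}{\mathcal G}\newcommand{\CI}{\mathcal I}
\newcommand{\CO}{\mathcal O}\newcommand{\CX}{\mathcal X}\newcommand{\CY}{\mathcal Y}
\newcommand{\sS}{\mathscr S}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\loc}{\mathrm{loc}}\newcommand{\reg}{\mathrm{reg}}
\newcommand{\nor}{\mathrm{nor}}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\Map}{Map}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
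\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Regular modifications of wildly ramified local models with parahoric level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Pappas's conjecture on equivariant regular modifications for local models of abelian type, at every prime and every parahoric level, under a condition which concerns only Weil restrictions. The absolutely simple factors may be wildly ramified. In particular, the conjecture holds at $p=2$ for unitary groups of every signature, for orthogonal groups, and for their products.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
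Let $F_0$ be a finite extension of $\BQ_p$. A local model triple $(G,\mu,\CG)$ consists of a connected reductive group $G$ over $F_0$, a conjugacy class $\mu$ of minuscule cocharacters, and a parahoric model $\CG$ of $G$. Its local model $\BM^\loc_{\CG,\mu}$ is a normal flat projective scheme over the integers of the reflex field, with reduced special fiber. Its existence was conjectured by Scholze--Weinstein \cite{SW} and proved in \cite{AGLR,GL}. The parahoric model $\CG^\ad$ of $G^\ad$ acts on it.

Local models describe the singularities of an integral model $\sS$ of a Shimura variety through a local model diagram
\begin{equation}\label{eq-diagram}
\sS\xleftarrow{\ \pi\ }\widetilde\sS\xrightarrow{\ q\ }\BM^\loc_{\CG,\mu},
\end{equation}
in which $\pi$ is a $\CG^\ad$-torsor and $q$ is smooth and equivariant. For $p>2$, such diagrams come from the work of Kisin, Pappas and Zhou \cite{KP,KPZ}. For $p=2$, Kim--Madapusi \cite{KM} treated hyperspecial level, and Yang \cite{Y1} constructed diagrams in two further situations. One of them is that of wildly ramified odd unitary groups of signature $(n-1,1)$ with special level.

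These integral models are usually singular, whereas arithmetic intersection theory calls for regular ones. Through \eqref{eq-diagram}, regular models would be supplied by the following conjecture of Pappas.

\begin{conj}[{\cite[\S 2.12]{Pa}, \cite[\S 8.4]{PRS}; see \cite[\S 1]{YZZ2}}]\label{conj}
There is a $\CG$-equivariant proper birational morphism $\BM^\reg\to\BM^\loc_{\CG,\mu}$, an isomorphism on generic fibers, such that $\BM^\reg$ is regular and its special fiber is a possibly non-reduced divisor with simple normal crossings.
\end{conj}

Cases of the conjecture are due to Pappas \cite{Pa}, Kr\"amer \cite{Kr}, Genestier \cite{Ge}, Faltings \cite{Fa} and Pappas--Zachos \cite{PaZa}, among others; see \cite[Table 1]{YZZ1}. Recently Yang--Zachos--Zhao \cite{YZZ1,YZZ2} proved it for symplectic and even orthogonal groups at maximal parahoric level and odd $p$. These results rest on explicit affine charts. For wildly ramified unitary groups even the charts are available only in special cases, such as those of \cite{Y2}. Our proof uses no equations for the local model.

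\subsection{Main results}
Write
\[
G^\ad_{\breve F_0}=\prod_j\Res_{K_j/\breve F_0}G_j
\]
with $G_j$ absolutely simple. Then $\mu$ has a component $\mu_\sigma$ for each $\breve F_0$-embedding $\sigma$ of each $K_j$ into an algebraic closure. Let $\Sigma_j$ be the set of embeddings of $K_j$ with $\mu_\sigma\neq1$. We ignore the factors with $\Sigma_j=\emptyset$, and impose two conditions on the others.
\begin{enumerate}
\item[(H1)] The group $G_j$ is classical and is split by an extension of degree at most $2$. Over this extension its simply connected cover has a minuscule irreducible representation $V$ on which every $\mu_\sigma$ with $\sigma\in\Sigma_j$ has exactly two weights, for each extension of $\sigma$.
\item[(H2)] The degree of $K_j$ over the subfield on which all $\sigma\in\Sigma_j$ agree is prime to $p$.
\end{enumerate}
Condition (H1) holds for every triple arising from a Shimura datum of abelian type \cite[\S 2.3]{De}. Condition (H2) holds if $K_j/\breve F_0$ is tame, or if $\Sigma_j$ has one element. It does not restrict the ramification of $G_j$.

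\begin{thm}\label{thm1}
Let $p$ be any prime and $\CG$ any parahoric group scheme. Assume \textup{(H1)} and \textup{(H2)}, and let $E$ be any finite extension of the reflex field. Then $\BM^\loc_{\CG,\mu}\otimes\CO_E$ has a blow-up $\BM^\reg$, with $\CG^\ad$-invariant center supported on the special fiber, which is regular and whose special fiber is a possibly non-reduced divisor with simple normal crossings.

In particular, Conjecture \ref{conj} holds for $(G,\mu,\CG)$.
\end{thm}

For $p=2$ the theorem applies to wildly ramified unitary groups of every rank and signature, and to wildly ramified orthogonal groups. It also applies to products of such groups attached to different quadratic extensions. The splitting fields need not lie in $E$. For instance, $E=\BQ_2$ is allowed for a unitary group of signature $(m,m)$ attached to $\BQ_2(\sqrt{-1})$.

\begin{corollary}\label{cor1}
Let $(\mathbf G,\mathbf X)$ be a Shimura datum of abelian type, and write $\mathbf G^\ad=\prod_i\Res_{\mathbf F_i/\BQ}\mathbf G_i$ with $\mathbf G_i$ absolutely simple. Suppose that, for each $i$, either $\mathbf F_i$ is tamely ramified at $p$ or $\mathbf G_i$ is non-compact at only one real place.
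\begin{enumerate}
\item Conjecture \ref{conj} holds for the local models of $(\mathbf G,\mathbf X)$ at every place above $p$ and every parahoric level.
\item Every integral model $\sS$ with a diagram \eqref{eq-diagram} has a blow-up, supported on the special fiber, which is regular and whose special fiber has simple normal crossings. The same holds after any finite extension of the base.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not prove Conjecture \ref{conj} in full. Exceptional and trialitarian groups are excluded. So are Weil restrictions violating (H2), such as those attached to Hilbert modular varieties at wildly ramified primes. We also construct no new diagrams \eqref{eq-diagram}. At $p=2$, Corollary \ref{cor1} (2) applies to the wildly ramified models of \cite[Theorem 1.2]{Y1} and to their products; for other wildly ramified groups the diagram is a hypothesis.
\end{remark}

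\subsection{Strategy of the proof}
We place the local model in a family with a $\BG_m$-action which rescales the uniformizer. Each orbit in the special fiber has a slice which is contracted by this action. The weighted blow-up of the orbit is then, up to smooth morphisms and normalization, a base change of the same family with that orbit removed. Thus the orbits can be removed one after another.

For a tame group the process ends when the uniformizer has been rescaled to a unit. For a wild group it does not, because the quadratic polynomial defining the splitting field is still inseparable modulo $2$. We therefore run a second process, which rescales a disc containing the two roots. This disc need not have a rational center. The main observation is that translation of the disc is transversal to every singular orbit. A coordinate of the local model itself can therefore serve as the center, and no extension of the base is needed.

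What remains is a product of discs without rational centers, whose radii are monomials. It is a quotient of a regular scheme by a wild Galois group, of arbitrarily large order when there are many factors. We show that a toric subdivision makes the orbit relation flat, and hence makes the quotient regular. Torification \cite{AT} completes the proof.

Several ingredients have precedents. Replacing the uniformizer by a variable is the idea of Pappas--Zhu \cite{PZ}, extended to wild groups by Louren\c{c}o and in \cite{FHLR}. Our comparison of degrees is a weak form of the coherence argument used there. Successive blow-ups of conical strata appear in \cite{MP}, and inductions in which a blow-up reproduces a simpler chart appear in \cite{YZZ1,YZZ2}. We present the weighted blow-ups of \cite{ATW} by their $\BG_m$-torsors, as in \cite{Wl}. For groups of prime order, the flatness criterion is that of Kir\'aly--L\"utkebohmert \cite{KL}.

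\subsection{Organization}
In \S\ref{sec-families} we construct the two families and their slices. In \S\ref{sec-functions} we define the functions which prescribe the blow-ups. In \S\ref{sec-blowups} we describe the blow-ups locally and prove Theorem \ref{thm1}. Appendix \ref{app} treats the wild quotient.

\subsection*{Notations}
Let $C$ be an algebraic closure of $\breve\BQ_p$, with valuation $v$, integers $\CO_C$ and residue field $k$. By (H2), there is a finite tame extension $\widetilde E$ of $\breve E$ containing $\sigma(K_j)$ for all $j$ and all $\sigma\in\Sigma_j$. Let $\CO$ be its ring of integers. Put $M=\BM^\loc_{\CG,\mu}\otimes\CO$, and let $X$ be its generic fiber. Let $x$ be the barycenter of the facet of $\CG^\ad$ over $\breve F_0$.

A \emph{model} is a separated normal flat $\CO$-scheme of finite type. If an $\CO$-scheme $Z$ has normal generic fiber $Z_\eta$, then $Z^\nor$ denotes the normalization of the closure of $Z_\eta$ in $Z$.

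\section{Graded families of local models}\label{sec-families}
In this section we fix $j$ and write $\Sigma=\Sigma_j$ and $K_1=K_j$. Let $K\subset K_1$ be the subfield in (H2). We embed $K$ in $C$ by the common restriction of the $\sigma\in\Sigma$. Its image lies in $\breve E$, because $\Gal(C/\breve E)$ permutes $\Sigma$. Write $K_1=K(\varpi)$, where $t=\varpi^e$ is a uniformizer of $K$ and $p\nmid e$.

\subsection{Root operators}\label{subsec-roots}
The group $G_j$ is quasi-split. Let $F$ be its splitting field and put $f=[F:K_1]\le2$. Let $H$ be the split simply connected group over $\BZ$ of the same type, and $\theta$ the pinned automorphism of order $f$ defining $G_j$. If $f=1$, put $u=\varpi$. If $f=2$, the norm $F^\times\to K_1^\times$ is surjective, so $F$ has a uniformizer $u$ with
\begin{equation}\label{eq-u}
u^2-\eta\varpi u+\varpi=0,\qquad \eta=\textstyle\sum_{i=0}^{e-1}\eta_i\varpi^i,\quad\eta_i\in\CO_K .
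\end{equation}
Put $\delta=v(u)$. We extend each $\sigma\in\Sigma$ to $F$, and so regard $\mu_\sigma$ as a dominant coweight of $H^\ad$.

Let $V$ be as in (H1), with its basis $(e_\chi)$ of weight vectors over $\BZ$. We use all such $V$ at once, taking products over $V$ without showing this in the notation. The exception is type ${}^2A_{2m}$, where we use only the standard representation.

Let $R$ be a ring. Put $R'=R$ if $f=1$. If $f=2$, let $R'=R[u]/(Q)$ with $Q$ monic quadratic, and write $c\mapsto\bar c$ for the conjugation. Each relative root $a$ has operators $x_a(c)$ on $V\otimes R'$, as follows.
\begin{enumerate}[label=(\alph*)]
\item Outside type ${}^2A_{2m}$, choose a $\theta$-invariant Chevalley system, and let $\alpha$ be a root above $a$. If $\theta\alpha=\alpha$, put $x_a(c)=x_\alpha(c)$ for $c\in R$. Otherwise put $x_a(c)=x_\alpha(c)x_{\theta\alpha}(\bar c)$ for $c\in R'$.
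\item In type ${}^2A_{2m}$, use the basis $e_{-m},\dots,e_m$ and the skew-hermitian form
\[
\textstyle\sum_{i>0}(y_i\bar z_{-i}-y_{-i}\bar z_i)+(\bar u-u)y_0\bar z_0 .
\]
For the multipliable root $a=\epsilon_i$ and $c\in R'$, the operator is
\[
e_{-i}\mapsto e_{-i}+ce_0\pm uc\bar c\,e_i,\qquad e_0\mapsto e_0\pm(u-\bar u)\bar c\,e_i,
\]
where $\pm$ is the sign of $i$. For $a=2\epsilon_i$ it has the single off-diagonal entry $c\in R$. For the other roots it has the usual two off-diagonal entries $c$ and $\pm\bar c$, with $c\in R'$.
\end{enumerate}
Let $D_a(c)$ be the derivative of $\xi\mapsto x_a(\xi c)$ at $\xi=0$.

Now take $R=K_1$ and $R'=F$, and choose the apartment so that it contains $x$. Define an additive norm on $V\otimes F$ by
\[
\nu\big(\textstyle\sum c_\chi e_\chi\big)=\min_\chi\big(v(c_\chi)+\nu(e_\chi)\big),\qquad\nu(e_\chi)=\langle\chi,x\rangle,
\]
except that $\nu(e_0)=\delta/2$ in (b). The \emph{depth} of $x_a(c)$ is $v(c)+a(x)$, increased by $\delta/2$ if $a$ is multipliable. This is the Bruhat--Tits valuation at $x$ \cite[\S\S 4.1--4.3]{BT}. In (b) the reason is that $v(uc\bar c+y)=\min(v(uc\bar c),v(y))$ for $y\in K_1$, whatever $p$ is.

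The affine roots $\psi$ correspond to the pairs $(a,c_\psi)$, where $c_\psi$ is a power of $\varpi$ or of $u$ according as the parameter lies in $R$ or in $R'$. The value $\psi(x)$ is the depth. Put $D_\psi=D_a(c_\psi)$. The formulas show that an operator of depth $\geq0$ preserves $\nu$. They also show that
\begin{equation}\label{eq-exact}
\text{$D_a(c)$ has an entry $\pm c$, and this entry raises $\nu$ by exactly the depth.}
\end{equation}
We scale $v$ so that, for all $j$, the numbers $\delta/2$ and $\nu(e_\chi)$ are integers.

\subsection{The two families}
Each family has a graded base $B$ and graded lattices in $V\otimes R'$ or a localization of it. We use the same letters for variables and for their original values.

\subsubsection*{Type I}
Put $A=\CO[\omega,\eta_0,\dots,\eta_{e-1}]$ and $R=A[\varpi]/(\varpi^e-\omega^e)$, and define $R'$ by \eqref{eq-u}. If $f=1$, omit the $\eta_i$. The grading is
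\[
\deg u=\delta,\quad\deg\omega=\deg\varpi=f\delta,\quad\deg\eta_i=-(2i+1)\delta,\quad\deg e_\chi=\nu(e_\chi).
\]
Fix $\omega_0\in\CO$ with $\omega_0^e=t$. If $\sigma(\varpi)=\zeta\omega_0$, we also write $\sigma$ for the map $R\to A$ sending $\varpi$ to $\zeta\omega$. Let $B$ be obtained from $\Spec A$ by adjoining a root $u_\sigma$ of $\sigma(Q)$ for every $\sigma\in\Sigma$ with $\theta\mu_\sigma\ne\mu_\sigma$. For such $\sigma$ we have $\sigma(u)\in\CO$, because $\Gal(C/\widetilde E)$ fixes both $\sigma|_{K_1}$ and $\mu$. So the original values give a point $b_*\in B(\CO)$.

Let $\Lambda_r$ be the sum of the $u^nR'e_\chi$ with $n\delta+\nu(e_\chi)\ge r$. Here $r$ runs over the jumps in $[0,v(t))$. Each $\Lambda_r$ has a homogeneous $A$-basis consisting of elements $u^n\varpi^ie_\chi$. At $b_*$ this basis is orthogonal for $\nu$. Let $B_0\subset B_k$ be the locus $\omega=0$.

\subsubsection*{Type II}
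Let $f=2$ and fix $\sigma\in\Sigma$. Put $R=A=\CO[q_1,q_2]$ and $Q=u^2-q_1u+q_2$, with $\deg q_i=i\delta$. Let $B=\Spec A$, with a root $u_\sigma$ of $Q$ adjoined if $\theta\mu_\sigma\neq\mu_\sigma$. Replace $\Sigma$ by $\{\sigma\}$ and $x$ by the special vertex $0$, and use the single lattice $\Lambda_0=\bigoplus R'e_\chi$. The group $\BG_a$ acts on these data by translating $u$. Let $B_0\subset B_k$ be the locus where $Q$ is a square.

\medskip
In either type, let $o\in B_0(k)$ be the origin. In type II the orbit map $\BG_{a,k}\to B_0$ of $o$ is finite and bijective. Let $B^\circ\subset B_\eta$ be the dense open set over which $R'$ is \'etale and, in type I, $\omega$ is invertible.

At a geometric point $b$ of $B^\circ$, the space $V\otimes R'_b$ is a sum of copies of $V$. Let $\CF_\mu$ be the sum, over $\sigma\in\Sigma$, of the top weight space of $\mu_\sigma$ in the copy $(\sigma,u_\sigma)$ and, if $f=2$, that of $\theta\mu_\sigma$ in the copy $(\sigma,\bar u_\sigma)$. No choice of root is needed if $\theta\mu_\sigma=\mu_\sigma$. (Replace $\mu$ by $\mu^{-1}$ here if the sign convention for local models requires it.) Let $\CX_b$ be the orbit of $\CF_\mu$ under the group generated by the root operators. It is a flag variety of type $\mu$. We obtain
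\[
\CX\subset Y\subset\BF=\prod_r\Gr(\Lambda_r)_B ,
\]
where $\CX$ is smooth and proper over $B^\circ$ and $Y$ is its closure. We do not claim that $Y$ is flat over $B$.

A \emph{coordinate point} $w$ of the product of Grassmannians is one spanned by basis vectors. It is the origin of a standard affine chart $\BA_w$. The coordinate which measures the coefficient of $\beta'$ in $\beta+\cdots$ is given the weight $\deg\beta-\deg\beta'$. The coordinates on $B$ have their degrees as weights. For $\lambda\in\BG_m$, let $[\lambda]$ be the automorphism of $\BF$ which multiplies a coordinate of weight $d$ by $\lambda^{-d}$. It multiplies the Pl\"ucker--Segre coordinate $p_J$ by $\lambda^{\deg J}$, where $\deg J$ is the sum of the degrees of the basis vectors in $J$. The formulas of \S\ref{subsec-roots} are homogeneous, so $[\lambda]$ preserves $Y$. In type II, translations preserve $Y$ as well; in case (b), note that they fix $u-\bar u$.

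If $\psi(x)\geq0$, then $x_a(\xi c_\psi)$ preserves the lattices for every scalar $\xi$. In type I this uses the identities $\bar u=u(\eta\bar u-1)$ and $u=\bar u(\eta u-1)$. We get a family of automorphisms of $Y$ over $B$, parametrized by $\xi\in\BA^1$, which we call a \emph{root morphism}.

Let $y\in Y(k)$ lie over $B_0$ in type I, or over $o$ in type II. Put
\[
h(y)=\min\{\deg J\mid p_J(y)\ne0\}.
\]
In type II, extend $h$ over $B_0$ by requiring invariance under translations. The sets $\{h\ge c\}$ are closed, and $h$ is invariant under $\BG_m$. It is also invariant under root morphisms, because over these points they preserve the filtration by degree.

\subsection{The degenerate fibers}
Let $b\in B_0(k)$ in type I, and let $b=o$ in type II. We lift $b$ to $\tilde b\in B(\CO_C)$. In type I, take $\omega=\omega_0$ and $\eta_i\in\CO_K$. In type II, take $Q=u^2+\sigma(\varpi)$, and replace $(K,t)$ by $(K_1,\varpi)$. Then $R'_{\tilde b}=\CO_{F'}\otimes_{\CO_K}\CO_C$ for a totally ramified extension $F'/K_1$ of degree $f$. Hence \S\ref{subsec-roots} applies with $F'$ in place of $F$.

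Let $G'$ be the $K$-group generated by the root operators and the scalars $F'^\times$ on each $V\otimes F'$. Let $\CG'$ be its parahoric model at $x$. Let $T$ be the diagonal torus, $T_0$ its maximal split subtorus and $N$ its normalizer. The group $G'$ has a cocharacter with weights $0,1$ whose weight zero space is $\CF_\mu$. Let $M'$ be the corresponding local model. By functoriality there is a morphism
\[
\iota\colon M'\otimes\CO_C\longrightarrow\BF_{\tilde b},
\]
which identifies the generic fiber with $\CX_{\tilde b}$.

We recall what is known about $M'$ from \cite{AGLR,GL}. Its special fiber is reduced. The set $M'(k)\subset G'(K)/\CG'(\CO_K)$ is the admissible locus, and $\iota(g)=(g\Lambda_r/t\Lambda_r)_r$. This locus lies in one fiber of the Kottwitz map, and it is a finite union of orbits of elements $n\in N(K)$. The orbit of $n$ has dimension $\#\Psi(n)$, where
\[
\Psi(n)=\{\psi\mid\psi(x)\ge0>\psi(nx)\}.
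\]
The irreducible components are the closures of the orbits of maximal dimension, and each of these orbits contains the reduction of a $T$-fixed point of the generic fiber.

Note that $\iota(n)$ is a coordinate point. Since the bounded part of $T(K)$ fixes it, its $\CG'(\CO_K)$-orbit is also its orbit under the group generated by the root morphisms.

\begin{lemma}\label{lem-actual}
The map $\iota$ is injective on $k$-points. The vectors $D_\psi\cdot\iota(n)$ with $\psi\in\Psi(n)$ form a basis of the tangent space of the orbit of $\iota(n)$.
\end{lemma}
\begin{proof}
By \eqref{eq-exact}, $D_a(c)$ preserves all the chosen lattices if and only if its depth is $\ge0$. This is also true in type II, where both conditions say that $c$ is integral. Conjugating by $n$, we see that $D_a(c)$ preserves all the $n\Lambda_r$ if and only if its depth at $nx$ is $\geq 0$.

The vector $D_a(c)\cdot\iota(n)$ is the collection of induced maps $n\Lambda_r/t\Lambda_r\to\Lambda_r/n\Lambda_r$. Consider a non-trivial $k$-linear combination of those $D_\psi$, $\psi\in\Psi(n)$, which have a given gradient $a$. It lifts to some $D_a(c)$ of negative depth at $nx$, so it gives a non-zero vector. Different gradients give different characters of $T_0$. Hence the vectors are independent, and they form a basis by dimension.

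The stabilizer of the lattices contains $\CG'(\CO_K)$, so it is a union of double cosets of elements $n\in N(K)$. For these $n$, the first paragraph gives $\Psi(n)=\emptyset$. Thus $nx$ lies in the closure of the facet of $x$, and $n$ stabilizes that facet. An element which stabilizes the facet and has trivial Kottwitz invariant lies in $\CG'(\CO_K)$ \cite{HR}. This proves injectivity.
\end{proof}

\begin{corollary}\label{cor-M}
We have $M=\big(\prod_j (Y_j)_{b_*}\big)^\nor$, where $Y_j$ is the family of type \textup{I} for the $j$-th factor.
\end{corollary}
\begin{proof}
Local models are compatible with unramified base change, products and central extensions \cite[Proposition 2.3]{YZZ1}. So we may use the group $\Res_{K/\breve F_0}G'$ for $\tilde b=b_*$, with trivial cocharacter at the other embeddings of $K$. By flatness, its local model maps to the Grassmannians of quotients of the $\Lambda_r\otimes_{\CO_K}\CO$. The map on $k$-points is given by the same formula as $\iota$. It is therefore injective, and the morphism is finite. Finally, $M$ is normal because its special fiber is reduced.
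\end{proof}

\begin{prop}\label{prop-fiber}
\begin{enumerate}
\item We have $Y_b(k)=\iota(M'(k))$. In particular, every point of $Y_b(k)$ can be moved to a coordinate point by root morphisms.
\item Every coordinate point $w\in Y_o(k)$ has the form $\iota(n)$. Near $w$, the subset $\{h\ge h(w)\}$ of $Y_o$ is the orbit of $w$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $d$ be the Pl\"ucker--Segre degree of the fibers of $\CX$. By Lemma \ref{lem-actual}, $\iota$ maps the components of $M'_k$ birationally onto distinct subvarieties. Since $M'_k$ is reduced, the degrees of these subvarieties add up to $d$.

Every point of $Y_b(k)$ lies in the flat limit $Z$ of $\CX_{b'}$, for some $b'\in B(\CO_C)\cap B^\circ(C)$ lifting $b$. This limit is equidimensional of degree $d$, and it is stable under root morphisms. A $T$-fixed point of $\CX_{b'}$ is a sum of submodules of the lines $R'e_\chi$, whose dimensions do not depend on $b'$. The ring $R'_b\simeq k[u]/(u^{[F':K]})$ has only one ideal of each dimension, so the reduction of this point does not depend on $b'$ either. Hence $Z$ contains all components of $\iota(M'_k)$. Comparing degrees, we see that it has no others.

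(2) By (1), $Y_o$ is a union of Iwahori orbits of points $\iota(n)$. A rational point of the alcove gives a cocharacter of $T_0\times\BG_m$ which contracts each of these orbits to $\iota(n)$. Since $w$ is fixed by this torus, $w=\iota(n)$ for some $n$.

Suppose that $w$ lies in the closure of the orbit $\Omega$ of $w'=\iota(n')$, and that $h(w')\ge h(w)$. Then $h(w')=h(w)$. On the open part of $\overline\Omega$ where $h=h(w')$, keeping only the Pl\"ucker coordinates of degree $h(w')$ defines a morphism $\operatorname{gr}$, and $\operatorname{gr}(w)=w$. The set $\operatorname{gr}(\Omega)$ is the orbit of $w'$ under the root morphisms of depth zero, so it lies in $\Omega$. It is an orbit of the reductive quotient of $\CG'$. The stabilizer contains the parabolic subgroup defined by $\psi(n'x)\ge0$, so $\operatorname{gr}(\Omega)$ is closed. It therefore contains $w$, and $w\in\Omega$.
\end{proof}

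In type II with $\theta\mu_\sigma=\mu_\sigma$, call a point of $Y_o$ \emph{free} if its subspace is a free $k[u]/(u^2)$-module. Translates of free points are also called free. In all other cases no point is called free.

\begin{lemma}\label{lem-smooth}
\begin{enumerate}
\item Consider the open part of $B$ where $R'$ is \'etale and, in type \textup{I}, $\omega$ is invertible. Over it, there is a smooth $B$-scheme which is finite over $Y$ and equal to $\CX$ over $B^\circ$.
\item The function $h$ has the same value at all free points, and is larger at all other points. The morphism $Y\to B$ is smooth at free points.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) \'Etale locally $R'$ splits. The required scheme is then the product of the flag schemes $H/P_{\mu_\sigma}$ over $\BZ$. Its map to $\BF$ is finite because the Pl\"ucker bundle pulls back to an ample bundle.

(2) It is enough to consider a coordinate point $w$. We are in case (a), since no minuscule coweight of type $A_{2m}$ is $\theta$-invariant. If a subspace of dimension $2d$ has $m$ summands $R'_oe_\chi$ and $2d-2m$ summands $uR'_oe_\chi$, it contributes $(2d-m)\delta$ to $h$. This gives the first assertion.

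Since the vertex $0$ is special, $w$ comes from a translation in the convex hull of the relative Weyl orbit of our cocharacter. If $w$ is free, all weights of this translation on $V$ are $0$ or $1$. A vertex of the unit cube is an extreme point, so the translation belongs to that Weyl orbit. Hence $\CX\cap(B\times\BA_w)$ is a big cell. It consists of the graphs of the operators $\sum_aD_a(c_a)$, where $a$ runs over the roots of a unipotent radical. The $c_a$ occur as distinct matrix entries, so the closure of the big cell is a vector subbundle of $B\times\BA_w$.
\end{proof}

\subsection{Slices}
The next proposition contains the transversality of translations mentioned in the introduction.

\begin{prop}\label{prop-slice}
Let $w\in Y_o(k)$ be a coordinate point which is not free. Let $U$ be the affine space parametrizing an ordered product of the root morphisms in Lemma \ref{lem-actual}, followed in type \textup{II} by a translation. There is a subscheme $S$ of $Y\cap(B\times\BA_w)$ with the following properties. It is defined by setting some coordinates equal to zero and inverting one function of weight zero.
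\begin{enumerate}
\item $S$ contains $(o,w)$. In type \textup{I} it contains every $(b,w)\in Y$ with $b\in B_0$.
\item The action map $U\times S\to Y$ is \'etale along $\{0\}\times S$.
\item Let $S^+\subset S_k$ be the zero locus of the coordinates of positive weight, including those of $B$. Then $S^+$ is quasi-finite over $B$. We have $h=h(w)$ on $S^+$, and $h<h(w)$ at all other points of $S_k$ over $B_0$.
\end{enumerate}
\end{prop}
\begin{proof}
The root morphisms give independent homogeneous tangent vectors at $(o,w)$, in directions of weight $\le0$. In type II, translation gives a vector in a direction of weight $\delta>0$. We claim that it is non-zero. Its component along $B$ is non-zero unless $p=2$ and $\theta\mu_\sigma=\mu_\sigma$. In that case the vector is the map $\CF_w\to(\Lambda_0\otimes k)/\CF_w$ induced by $\partial/\partial u$, where $\CF_w$ is the subspace given by $w$. As $w$ is not free, $\CF_w$ has a summand $uR'_oe_\chi$, and the map sends $ue_\chi$ to $e_\chi\notin\CF_w$. This proves the claim.

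Choose $\dim U$ coordinates whose differentials are independent on these vectors. In type I, choose them among the coordinates of $\BA_w$. Let $\mathbb S\subset B\times\BA_w$ be their zero locus. Then $U\times\mathbb S\to\BF$ is \'etale at $(0,(o,w))$. To see this, compute differentials over $B$ in type I, and over $\CO$ in type II, where $B$ is an affine space. The inverse image of $Y$ is $U\times(\mathbb S\cap Y)$.

A closed $\BG_m$-stable set which misses the fixed point $(o,w)$ can be removed by inverting a function of weight zero. We obtain (2) in this way. Property (1) holds because, in type I, $(o,w)$ lies in the closure of the $\BG_m$-orbit of $(b,w)$.

In type I, the assertions about $h$ follow from the definition of the weights. By Proposition \ref{prop-fiber} (2), the fiber of $S^+$ over $o$ lies, near $w$, in the orbit of $w$. This orbit meets $\mathbb S$ in an isolated point. So $S^+\to B$ is quasi-finite at $(o,w)$, and we remove the locus where it is not quasi-finite.

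In type II, Proposition \ref{prop-fiber} (2) shows that near $(o,w)$ the set $\{h\geq h(w)\}$ is the union of the translates of the orbit of $w$. By the choice of $\mathbb S$, the point $(o,w)$ is isolated in the intersection of this set with $\mathbb S$. Remove the rest of the intersection. Then $S^+=\{(o,w)\}$, and (3) follows.
\end{proof}

\section{Slope functions}\label{sec-functions}
In this section we attach a concave polygon to each point of $X$. The lengths of its sides will prescribe the blow-ups.

\subsection{Construction}
Consider a family of either type, and a point $y\in\CX(C)$ over $b\in B(\CO_C)$. Since $Y$ is proper over $B$, we have $y\in Y(\CO_C)$. In type I, put $\tau_{\max}=v(\omega(b))/f\delta$. In type II, put $\tau_{\max}=v(\rho-\bar\rho)/\delta$, where $\rho,\bar\rho$ are the roots of $Q$, and first translate so that $\rho=0$. For $0\le v(\lambda)\le\tau_{\max}$ the point $[\lambda]y$ is again integral. Its reduction lies over $B_0$ exactly when $v(\lambda)<\tau_{\max}$. Define
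\[
\phi_y(\tau)=\min_J\big(v(p_J(y))+\tau\deg J\big),\qquad0\le\tau\le\tau_{\max},
\]
up to an additive constant. This function is concave and piecewise linear. Let $\ell_h(y)$ be the length of the interval on which its slope is $h$. Two facts are immediate.
\begin{enumerate}[label=(\roman*)]
\item The right derivative of $\phi_y$ at $v(\lambda)<\tau_{\max}$ is the value of $h$ at the reduction of $[\lambda]y$.
\item The polygon of $[\lambda]y$ is the part of the polygon of $y$ to the right of $v(\lambda)$.
\end{enumerate}
In type II, the center $\rho$ may be replaced by any center for which $[\lambda]b$ is integral. Indeed, this changes $[\lambda]y$ by an integral translation, which preserves the lattice. In particular the choice of root does not matter, and $\phi_y$ is invariant under integral translations.

Now let $y$ be of type I with $f=2$, and take $v(\lambda)=\tau_{\max}$. At $[\lambda]b$, the elements $\omega$ and $u$ are units. Since $p\nmid e$, the algebra $R$ splits, and every $\Lambda_r$ becomes $\bigoplus R'e_\chi$. Thus $[\lambda]y$ decomposes into points $y^\sigma$ of the families of type II, for $\sigma\in\Sigma$. Put $\ell_{\sigma,h}(y)=\ell_h(y^\sigma)$. Changing $\lambda$ by a unit multiplies the Pl\"ucker coordinates by units, so this is well defined.

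\begin{lemma}\label{lem-rootinv}
The functions $\ell_h$ and $\ell_{\sigma,h}$ are invariant under root morphisms with parameter in $\CO_C$. They are also invariant under automorphisms of $\CX_b$ which multiply each $e_\chi$ by a unit of $R'_b$.
\end{lemma}
\begin{proof}
Conjugation by $[\lambda]$ multiplies the parameter of a root morphism by $\lambda^{\psi(x)}\in\CO_C$. It maps $R'_b$ into $R'_{[\lambda]b}$. So the automorphisms in question preserve the lattices at every $[\lambda]b$, and hence preserve $\phi_y$. At the end of the polygon of type I, a root morphism becomes $x_a(c)$ with $c$ integral. On each component this is a product of root morphisms of type II with integral parameters.
\end{proof}

\subsection{Canonicity}
We apply the construction at $b_*$, where $\tau_{\max}=1$, for every $j$. This gives functions on $X(C)$. Let $I_j$ be the finite set of slopes of type I which occur in the $j$-th factor for some point of $X(C)$. Let $\Pi$ be the disjoint union of the $\Sigma_j$ with $f=2$. For $\sigma\in\Pi$, let $I_\sigma$ be the set of slopes of type II which occur, omitting the value of $h$ at free points. Put
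\[
I=\coprod_jI_j\sqcup\coprod_{\sigma\in\Pi}I_\sigma,\qquad\ell=(\ell_i)_{i\in I}\colon X(C)\longrightarrow\BQ_{\ge0}^I .
\]
For $\sigma\in\Pi\cap\Sigma_j$, put $\rho_\sigma=\sigma(u)$ and $\bar\rho_\sigma=\sigma(\bar u)$, and let $r_\sigma(\ell)=\delta\sum_{i\in I_j\cup I_\sigma}\ell_i$. Then $\ell$ takes values in the rational polytope
\begin{equation}\label{eq-Delta}
\Delta=\Big\{\ell\in\BR_{\ge0}^I\ \Big|\ \sum_{i\in I_j}\ell_i=1\text{ for all }j,\quad r_\sigma(\ell)\le v(\rho_\sigma-\bar\rho_\sigma)\text{ for all }\sigma\in\Pi\Big\}.
\end{equation}
The sets $I_\sigma$ are empty unless $p=2$.

\begin{prop}\label{prop-canonical}
The functions $\ell_i$ are invariant under $\CG^\ad(\CO_C)$. The continuous automorphisms of $C$ over $E$ permute them, and these permutations preserve $\Delta$.
\end{prop}
\begin{proof}
The group $\CG^\ad(\CO_C)$ is generated by the integral points of its big cell. The points of the root subgroups are products of root morphisms. A point $g$ of the torus acts by $e_\chi\mapsto(\chi-\chi_0)(g)e_\chi$, where $\chi_0$ is a fixed weight, and these multipliers are units. So the first assertion follows from Lemma \ref{lem-rootinv}.

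For the second assertion, we show that the polygons do not depend on our choices, except that a constant may be added to all slopes of a polygon. The assertion then follows by transport of structure, because $x$ and $\mu$ are defined over $E$.

The collection of $K$-representations $V\otimes F$ is intrinsic, and so is the subspace $\CF_y$ attached to $y\in X(C)$. Given the maximal split torus, \eqref{eq-exact} determines $\nu$ up to a constant, and this determines the $\Lambda_r$ up to powers of $t$. In type I, $\phi_y(\tau)$ is the sum over $r$ of the values on $\det\CF_y$ of the norms $\nu_{r,\tau}$. Here $\nu_{r,\tau}$ is the point at time $\tau$ on the geodesic, in the space of norms over $C$, from the norm of $\Lambda_r$ to $\nu\otimes C$.

In type II, the norm at time $\tau$ is the direct sum of its restrictions to the spaces $Fe_\chi\otimes_{K_1,\sigma}C$. On each of these it is the norm of a module generated by $e_\chi$ over an order in $C\times C$, shifted so that $e_\chi$ has value $\nu(e_\chi)$. For $e_0$ in case (b), the value is $\nu(e_0)+\tau\delta/2$. The order is determined by its conductor, which depends only on $\tau$ and $F/K_1$.

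So in both types the norms depend only on the torus and on $\nu$. Finally, two apartments containing $x$ are conjugate under the parahoric subgroup, which preserves the polygons by Lemma \ref{lem-rootinv}.
\end{proof}

\section{Regular modifications}\label{sec-blowups}
In this section we perform the weighted blow-ups prescribed by the $\ell_i$. We compare the result with a product of discs, and then prove Theorem \ref{thm1}.

\subsection{Weighted blow-ups}
Let $Z$ be a model. By normality, a function on $Z_\eta$ which is integral at all points of $Z(\CO_C)$ is regular on $Z$. In particular, an affine model is determined by its generic fiber and its set of $\CO_C$-points.

A coherent ideal $\CI$ containing a power of $p$ defines a function $v(\CI)$ on $Z(\CO_C)$. We call $\ell=v(\CI)/n$ a \emph{model function}, and call it \emph{divisorial} if $\CI$ is invertible. The normalized blow-up of $\CI$ is universal among the models over $Z$ on which $\ell$ is divisorial.

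There is also a model $Z[\ell]$ which is universal among the models over $Z$ equipped with a function $s$ such that $v(s)=\ell$. On a chart of the normalized blow-up where $g$ generates $\CI$, it is the normalization of $\{s^n=\varepsilon g\}$, where $\varepsilon$ is an invertible variable. Its generic fiber is $Z_\eta\times\BG_m$. It is affine over the normalized blow-up, which is its quotient by $\BG_m$. These constructions commute with smooth base change.

\begin{lemma}\label{lem-descent}
Let $\ell_1,\dots,\ell_i$ be divisorial on $Z$, and put $P=Z[\ell_1]\cdots[\ell_i]$. Let $\ell$ be a function on $Z(\CO_C)$. Suppose that each point of $P(k)$ has a smooth neighborhood on which $\ell$ is a model function. Then $\ell$ is a model function on $Z$.
\end{lemma}
\begin{proof}
Take $n$ sufficiently divisible. If $n\ell=v(\CI)$ on such a neighborhood, then the integral closure of $\CI$ is $\{g\mid v(g)\ge n\ell\}$. Integral closure commutes with smooth base change, so these ideals descend to $P$. The resulting ideal is stable under $\BG_m^i$, so it is generated by eigenfunctions. Locally on $Z$, a power of an eigenfunction is a function on $Z$ times a monomial in the units $\varepsilon$.
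\end{proof}

\subsection{The local structure}
Number the set $I=\{1,\dots,n\}$ so that the sets $I_j$ come first, and so that the slopes $h_i$ decrease within each $I_j$ and each $I_\sigma$. Let $W$ be the affine model with generic fiber $\BG_m^I\times\BA^\Pi$ and with
\begin{equation}\label{eq-W}
W(\CO_C)=\big\{(s,c)\ \big|\ v(s)\in\Delta,\quad v(c_\sigma-\rho_\sigma)\ge r_\sigma(v(s))\text{ for all }\sigma\in\Pi\big\}.
\end{equation}
It is constructed in the next proof. By \eqref{eq-Delta}, the condition is unchanged when $\rho_\sigma$ is replaced by $\bar\rho_\sigma$.

\begin{thm}\label{thm-local}
There is a tower $M=M_0\leftarrow M_1\leftarrow\dots\leftarrow M_n$ in which $\ell_i$ is a model function on $M_{i-1}$ and $M_i$ is the corresponding normalized blow-up. Put $P_i=M_i[\ell_1]\cdots[\ell_i]$. Then every point of $P_n(k)$ has a smooth neighborhood with a smooth morphism to $W$ which respects the functions $s_1,\dots,s_n$.
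\end{thm}

\begin{proof}
Note that $P_i=P_{i-1}[\ell_i]$, by the universal properties.

\emph{Step 1: comparison schemes.} We define affine models $W_i$, each with a morphism to the product of the bases $B$ of the families in use. We begin with $W_0=\Spec\CO$, the families of type I, and the points $b_*$. Suppose that the index $i+1$ belongs to the family $Y\to B$, and let $b\colon W_i\to B$ be the current morphism. Let $W_{i+1}$ be the normalized closure of the image of
\[
W_{i,\eta}\times\BG_m\longrightarrow W_i\times\BA^1\times B,\qquad(z,s)\longmapsto\big(z,\,s,\,[s]b(z)\big).
\]
Put $s_{i+1}=s$. The new morphism to $B$ is the last projection. The morphisms to the other bases are unchanged. Put
\[
\CY_i=\big(W_i\times_{\prod B}\textstyle\prod Y\big)^\nor .
\]

When the sets $I_j$ are exhausted, we change families. We replace $W_i$ by the product of $\BA^\Pi$ with the open set where all the $\omega$ are units. We replace each family of type I with $f=2$ by its components of type II, and translate the $\sigma$-component by the coordinate $c_\sigma$ of $\BA^\Pi$. The new $\CY_i$ is the product of $\BA^\Pi$ with an open part of the old one. Indeed, both are normalized closures of the same variety in the same product of Grassmannians.

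From then on, the morphism $W_i\to B$ for $\sigma$ is equivariant for an action of $\BG_a$ on $W_i$. This action translates $c_\sigma$ by a multiple of a monomial in the $s_k$, and fixes the other coordinates. It extends from the generic fiber because it preserves integral points. Finally, multiply $c_\sigma$ by $\prod_{i\in I_j}s_i^\delta$ to return to the original coordinate $u$. The conditions defining $W_n(\CO_C)$ then become \eqref{eq-W}, so $W_n=W$.

Let $\CY_i^\circ\subset\CY_i$ be obtained by removing the closed sets $\{h\ge h_k\}$, for all $k\le i$ belonging to a family in use. Every $\CO_C$-point of $\CY_i$ is obtained from a point of $X(C)$ by rescaling and translation. By fact (i) of \S\ref{sec-functions}, every value of $h$ on $\CY_i$ is therefore a slope which occurs for $X$. This has three consequences.
\begin{itemize}
\item On $\CY_i^\circ$ we have $h\le h_{i+1}$ in the family to which $i+1$ belongs.
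\item When the $I_j$ are exhausted, all the $\omega$ are units on $\CY_i^\circ$. So nothing is lost in the change of families.
\item By Lemma \ref{lem-smooth}, $\CY_n^\circ\to W$ is smooth.
\end{itemize}

\emph{Step 2: the inductive claim.} The schemes $P_i$ and $\CY_i$ both carry the functions $s_1,\dots,s_i$ and $\ell_{i+1},\dots,\ell_n$. On $\CY_i$, the latter are computed from the components in the families $Y$. Call two $k$-points of such schemes \emph{equivalent} if they have a common smooth neighborhood on which these functions agree.

We claim that every point of $P_i(k)$ is equivalent to a point of $\CY_i^\circ$. For $i=0$ this is Corollary \ref{cor-M}, and for $i=n$ it gives the theorem. Put $\ell=\ell_{i+1}$ and let $y\in\CY_i^\circ(k)$. By Lemma \ref{lem-descent} and smooth base change, it is enough to show two things: that $\ell$ is a model function on a smooth neighborhood of $y$, and that each point of $\CY_i^\circ[\ell]$ above $y$ is equivalent to a point of $\CY^\circ_{i+1}$.

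Suppose first that $y$ lies outside the closed set $\{h=h_{i+1}\}$. Then $\ell=0$ near $y$, and the construction $[\ell]$ only adds a factor $\BG_m$. The automorphism $[s]$ identifies the result with an open part of $\CY_{i+1}^\circ$.

Suppose now that $h(y)=h_{i+1}$. Root morphisms and translations with parameters in $\CO$ act on $\CY_i$, and they preserve all our functions by \S\ref{sec-functions}. By Proposition \ref{prop-fiber}, we may therefore assume that $y$ maps to a point $(b,w)\in Y$, where $w$ is a coordinate point and, in type II, $b=o$. Then $(o,w)\in Y$, because it is a limit of $(b,w)$ under $\BG_m$. The point $w$ is not free, so Proposition \ref{prop-slice} gives $U$ and $S$.

Define $Z$ and $Z'$ in the same way as $\CY_i$ and $\CY_{i+1}$, with $Y$ replaced by $S$. The action maps
\[
U\times Z\longrightarrow\CY_i,\qquad U\times Z'\longrightarrow\CY_{i+1}
\]
are normalized base changes of $U\times S\to Y$. In type II this uses the action of $\BG_a$ on $W_i$ and $W_{i+1}$. So they are \'etale along the zero sections, and the pullbacks of our functions do not depend on the factor $U$. Hence we may replace $\CY_i$ and $\CY_{i+1}$ by $Z$ and $Z'$.

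\emph{Step 3: the blow-up of the slice.} On $Z(\CO_C)$ we have
\begin{equation}\label{eq-min}
\ell=\min_g\ v(g)/\wt(g),
\end{equation}
where $g$ runs over the coordinates of positive weight on $B\times\BA_w$. To see this, take a point of $Z(\CO_C)$ with image $y'\in S(\CO_C)$, and let $m$ be the right side. For $0\le v(\lambda)\le m$ the point $[\lambda]y'$ lies in $S(\CO_C)$. Its reduction lies in $S^+$ if $v(\lambda)<m$, and outside $S^+$ if $v(\lambda)=m$. Now \eqref{eq-min} follows from fact (i) and Proposition \ref{prop-slice} (3). In particular, $\ell$ is a model function on $Z$.

The same observation shows that $[s]$ defines a morphism $\kappa\colon Z[\ell]\to Z'$. It is an isomorphism on generic fibers. We check that it is quasi-finite. By \eqref{eq-min} and the universal property, $Z[\ell]$ is an open part of the normalized closure of the graph of $\kappa_\eta$ in $Z\times Z'$, namely the part where some rescaled coordinate of positive weight is invertible. So it is enough to bound the possible images in $Z$ of the points above a given point of $Z'(k)$. Their images in $W_i$ and in the other families are determined. If $s\ne0$, so is their image in $S$. If $s=0$, their image in $S$ lies in a given fiber of $S^+\to B$, and this fiber is finite.

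By Zariski's main theorem, $\kappa$ is an open immersion. Its image avoids $S^+$, so it avoids $\{h\ge h_{i+1}\}$. By fact (ii), $\kappa$ preserves $\ell_{i+2},\dots,\ell_n$. This completes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
\emph{Step 1: subdivision.} Choose a finite Galois extension $L/\widetilde E$ containing all the $\rho_\sigma$, with uniformizer $\pi_L$. Let $\Phi$ be the concave function of Appendix \ref{app}. Consider $\Phi((r_\sigma)_\sigma)$ as a function on $\Delta$, and take the sum of its conjugates under the permutations in Proposition \ref{prop-canonical}. The domains of linearity of this sum subdivide $\Delta$. Let $\mathcal T$ be the barycentric subdivision of that subdivision.

The triangulation $\mathcal T$ is invariant, and $\Phi((r_\sigma)_\sigma)$ is affine on each simplex. Barycentric subdivision preserves projectivity. So the maximal simplices are the domains of linearity of an invariant rational concave function $\Theta\ge0$. The $\ell_i$ are divisorial on $M_n$, so $\Theta(\ell)$ is a model function there. Let $M^\sharp\to M_n$ be its normalized blow-up. For each maximal simplex $\Delta'$, the points with $\ell\in\Delta'$ are the $\CO_C$-points of an open subscheme of $M^\sharp$.

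Let $d=\dim\Delta$. Label each vertex of $\mathcal T$ by the dimension $l\in\{0,\dots,d\}$ of the cell whose barycenter it is. Let $\ell'_l$ be $v(\pi_L)/m$ times the barycentric coordinate of $\ell$ with label $l$. Choose $m$ so divisible that, on each maximal simplex, every $\ell_i$ is a combination of the $\ell'_l$ with non-negative integer coefficients. The functions $\ell'_l$ are divisorial on $M^\sharp$. Each of them is invariant under $\CG^\ad(\CO_C)$ and under the automorphisms of $C$ over $E$. Put
\[
P^\sharp=M^\sharp[\ell'_0]\cdots[\ell'_d],
\]
and call the new functions $z_0,\dots,z_d$. By the universal properties, the action of $\CG^\ad$ and the semilinear Galois action lift to $M^\sharp$ and to $P^\sharp$.

\emph{Step 2: regularity.} Fix a maximal simplex $\Delta'$. Apply the construction of Step 1 to $P_n$ and to $W$, with $v(s)$ in place of $\ell$, and restrict to $\Delta'$. Each $s_i$ becomes a unit times a monomial in the $z_l$. So from $P_n$ we obtain the product of $\BG_m^I$ with the part of $P^\sharp$ over $\Delta'$. From $W$ we obtain the product of $\BG_m^I$ with the scheme $\Spec\mathcal R^\Gamma$ of Theorem \ref{thm-wild}, as one sees by comparing generic fibers and $\CO_C$-points.

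By Theorems \ref{thm-local} and \ref{thm-wild}, $P^\sharp$ is regular. Moreover $z_0\cdots z_d=0$ is a divisor with simple normal crossings, whose support is the special fiber.

\emph{Step 3: descent to $\CO_E$.} The quotient of $M^\sharp$ by $\Gal(\widetilde E/\breve E)$ is a normal projective modification of $\BM^\loc_{\CG,\mu}\otimes\CO_{\breve E}$. It has a relatively anti-ample effective Cartier divisor supported on the special fiber. Adding its finitely many Frobenius conjugates, we may take this divisor to be invariant. The modification is then the blow-up of a Frobenius-stable ideal containing a power of $p$. So it descends to a modification $M^\sharp_E$ of $\BM^\loc_{\CG,\mu}\otimes\CO_E$.

Multiples of the divisors defining the $\ell'_l$ descend too. This gives $P^\sharp_E\to M^\sharp_E$, whose normalized base change to $\CO$ is $P^\sharp\to M^\sharp$. On $P^\sharp_E$, a uniformizer of $E$ is a unit times $(z_0\cdots z_d)^{m[L:\breve E]}$. The extension $\widetilde E/\breve E$ is tame, and its degree divides this exponent. Therefore $P^\sharp\to P^\sharp_E\otimes\CO_{\breve E}$ is finite \'etale. So the conclusion of Step 2 holds for $P^\sharp_E$.

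\emph{Step 4: removal of the torus.} We use the following theorem of Abramovich--Temkin \cite[Theorems 1.1.2 and 1.1.3]{AT}. Let a split torus act relatively affinely on a regular scheme, preserving each component of a divisor with simple normal crossings. Suppose that the complement of the divisor is the inverse image of an open set in the quotient, and that the action on it is free. Then the quotient has a blow-up, trivial over that open set, which is log regular with respect to the complement of that open set. The ideal blown up is functorial for surjective, strongly equivariant, strict morphisms.

We apply this to $\BG_m^{d+1}$ acting on $P^\sharp_E$. The quotient is $M^\sharp_E$, and the action is free on the generic fiber. We obtain a blow-up $M^\flat\to M^\sharp_E$ which is trivial on the generic fiber and log regular with respect to the special fiber. The projection and the action $\CG^\ad\times P^\sharp_E\to P^\sharp_E$ are base changes of smooth surjections onto $M^\sharp_E$. By functoriality, the two pullbacks of the ideal agree. Hence $\CG^\ad$ acts on $M^\flat$.

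Finally, a log regular scheme has a resolution by log blow-ups, whose boundary has simple normal crossings, and which is functorial for strict smooth surjections \cite{Ni}, \cite[\S 3.4]{IT}. This gives an equivariant resolution $\BM^\reg\to M^\flat$. The composite $\BM^\reg\to\BM^\loc_{\CG,\mu}\otimes\CO_E$ has a relatively anti-ample effective divisor $D$ supported on the special fiber. As $\CG^\ad$ has connected fibers, $D$ is invariant. The composite is the blow-up of the direct image of $\CO(-nD)$ for $n$ large. \qed

\begin{proof}[Proof of Corollary \ref{cor1}]
The hypotheses imply (H1) and (H2), which gives (1). For (2), pull back the invariant ideal of Theorem \ref{thm1} along $q$, descend it along $\pi$, and blow it up. Blow-ups commute with smooth base change, so the result is regular. The components of the special fiber of $\BM^\reg$ are invariant, so their pullbacks descend as well, and the crossings are simple.
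\end{proof}

\appendix
\section{Products of discs and wild Galois quotients}\label{app}
In this appendix we prove the regularity statement used in Step 2 of the proof of Theorem \ref{thm1}. It holds for an arbitrary Galois group.

Let $L/\widetilde E$ be a finite Galois extension, with group $\Gamma$ of order $g$ and uniformizer $\pi_L$. Let $(\rho_\sigma)_{\sigma\in\Pi}$ be a finite family of elements of $L$. Define functions $\Gamma\to L$ by
\[
a_0(\gamma)=\gamma(\pi_L)/\pi_L,\qquad a_\sigma(\gamma)=\rho_\sigma-\gamma(\rho_\sigma).
\]
Consider the monomials $a^{\mathbf k}=a_0^{k_0}\prod_\sigma a_\sigma^{k_\sigma}$ with all exponents in $\{0,\dots,g-1\}$, as vectors in $L^g$. They span $L^g$, because $a_0$ separates the elements of $\Gamma$. For $r\in\BR^\Pi$, put
\[
\Phi(r)=\min_{\mathbf k_1,\dots,\mathbf k_g}\Big(v\big(\det(a^{\mathbf k_1},\dots,a^{\mathbf k_g})\big)-\sum_{i,\sigma}k_{i,\sigma}\,r_\sigma\Big).
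\]
This is a concave rational piecewise affine function.

Let $m\geq1$, and let $\Delta'$ be the simplex defined by $v(z_l)\ge0$ and $m\sum_{l=0}^dv(z_l)=v(\pi_L)$. Let $z^{n_\sigma}$ be monomials in $z_0,\dots,z_d$. Assume that $v(z^{n_\sigma})\le v(a_\sigma(\gamma))$ on $\Delta'$, for all $\gamma\in\Gamma$. Put
\[
\mathcal R=\CO_L[z_0,\dots,z_d,\varepsilon^{\pm1},(y_\sigma)_{\sigma\in\Pi}]\big/\big(\pi_L-\varepsilon(z_0\cdots z_d)^m\big),\qquad c_\sigma=\rho_\sigma+z^{n_\sigma}y_\sigma .
\]
The quotient of $\mathcal R$ by any non-empty set of the $z_l$ is smooth over $k$, of the expected dimension. So $\mathcal R$ is regular, and the $z_l$ define a divisor with simple normal crossings. By normality, $a_\sigma(\gamma)/z^{n_\sigma}\in\mathcal R$. Hence the action of $\Gamma$ on $\CO_L$ extends to $\mathcal R$, fixing the $z_l$ and the $c_\sigma$:
\begin{equation}\label{eq-action}
\gamma(\varepsilon)=a_0(\gamma)\,\varepsilon,\qquad\gamma(y_\sigma)=y_\sigma+a_\sigma(\gamma)/z^{n_\sigma}.
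\end{equation}
The scheme $\Spec\mathcal R^\Gamma$ is the affine model of $\BG_m^{d+1}\times\BA^\Pi$ whose $\CO_C$-points are the $(z,c)$ with $v(z)\in\Delta'$ and $v(c_\sigma-\rho_\sigma)\ge v(z^{n_\sigma})$.

\begin{thm}\label{thm-wild}
Suppose that $\Phi\big((v(z^{n_\sigma}))_\sigma\big)$ is an affine function on $\Delta'$. Then $\mathcal R$ is finite and faithfully flat over $\mathcal R^\Gamma$. The ring $\mathcal R^\Gamma$ is regular, and $z_0\cdots z_d=0$ is a divisor with simple normal crossings on its spectrum.
\end{thm}

\begin{proof}
Let $\mathcal A$ be the image of
\[
\mathcal R\otimes_\CO\mathcal R\longrightarrow\Map(\Gamma,\mathcal R),\qquad b\otimes b'\longmapsto\big(\gamma\mapsto b\,\gamma(b')\big).
\]
We have $\CO_L=\CO[\pi_L]$. So by \eqref{eq-action}, the $\mathcal R$-algebra $\mathcal A$ is generated by $a_0^{\pm1}$ and the $a_\sigma/z^{n_\sigma}$. Each generator satisfies a monic equation of degree $g$ over $\mathcal R$, and for $a_0$ the constant term is a unit. Thus $\mathcal A$ is spanned as an $\mathcal R$-module by the elements $a^{\mathbf k}\prod_\sigma z^{-k_\sigma n_\sigma}$.

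Each maximal minor of this spanning family is an element of $L$ times a monomial in the $z_l^{-1}$. The valuations of the non-zero minors are affine functions on $\Delta'$, and their minimum is the function in the statement. As this minimum is affine, a single minor attains it on all of $\Delta'$. By normality, that minor divides all the others in $\mathcal R$. By Cramer's rule, $\mathcal A$ is free of rank $g$ over $\mathcal R$.

The closed subscheme $\Spec\mathcal A\subset\Spec\mathcal R\times_\CO\Spec\mathcal R$ is the closure of the orbit relation on the generic fiber. It is reflexive and symmetric, so both projections are finite and flat. The scheme of composable pairs is therefore flat over $\CO$, and transitivity follows from transitivity on the generic fiber. So $\Spec\mathcal A$ is a finite flat equivalence relation, and its ring of invariants is $\mathcal R^\Gamma$. By \cite[Tag 03BM]{Stacks}, $\mathcal R$ is finite and faithfully flat over $\mathcal R^\Gamma$.

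Regularity descends along faithfully flat maps. We apply this to $\mathcal R^\Gamma\to\mathcal R$ and to its quotient by each subset of the $z_l$. This proves the last assertion.
\end{proof}

\end{document}
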